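# A central limit theorem in non-convex stochastic homogenization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the minimal energy for a class of random, vectorial, non-convex integral functionals in dimensions 2, 3 and 4. The class includes multi-well energies of nonlinear elasticity, and neither the disorder nor the load is assumed small. Under two conditions that involve only the homogenized problem, the fluctuations on the scale $\varepsilon^{d/2}$ are Gaussian, with a variance given by a nonlinear version of the Mourrat–Otto formula. For every problem in the class, both conditions hold for a generic medium and load. Without them the limit can be non-Gaussian. The proof needs no corrector for the non-convex problem.

## 1. Introduction

Let $a$ be a stationary random field on $\mathbb R^d$, and consider the minimal energy

$$\mathcal E_\varepsilon=\inf_u\int_U\Big(W\big(a(x/\varepsilon),\nabla u\big)-P\cdot\nabla u\Big)\,dx$$

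of a body $U$ under a load $P$, where $u:U\to\mathbb R^m$ is subject to a boundary condition. A typical integrand is the stored energy of a polycrystal with several phases and random stiffness,

$$W(a,F)=\mu(a)\min_{1\le i\le k}\operatorname{dist}^2\big(F,SO(d)\,T_i(a)\big).\tag{1.1}$$

It is known [11, 21] that $\mathcal E_\varepsilon$ converges almost surely to the minimum of a deterministic functional with integrand $W_{\rm hom}$. We are interested in the law of the fluctuations of $\mathcal E_\varepsilon$.

For quadratic energies, Mourrat and Otto [23] proposed to complement homogenization by a central limit theorem, and they found the tensor that governs it. The resulting theory rests on the corrector and on its response to a local change of the medium. Neither is available when $W$ is not convex. Minimizers need not exist or be unique, the material can buckle on scales much larger than $\varepsilon$ [24], and a local change of $a$ may rearrange a minimizer everywhere.

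We prove that, for $d\le4$, the central limit theorem nevertheless holds:

$$\varepsilon^{-d/2}\big(\mathcal E_\varepsilon-\langle\mathcal E_\varepsilon\rangle\big)\ \Longrightarrow\ \mathcal N\Big(0,\int_U\mathsf Q(\nabla\bar u,\nabla\bar u)\Big).$$

Here $\bar u$ is the homogenized minimizer, and $\mathsf Q$ is computed from the first derivative of $W_{\rm hom}$ with respect to the medium. We assume that this derivative exists and that the homogenized problem is well posed. We then show that both assumptions are generic.

The main point is that the response of the energy to the noise at a point does not, on average, depend on the distant noise. Differentiability of $W_{\rm hom}$ determines the spatial averages of this response. It leaves open the possibility of a microscopic pattern whose position is fixed from far away. We rule this out by translating the noise inside a cube of side $R$ relative to the noise outside. The translation costs an energy of order at most $R^{d-2}$, while a pinned pattern would make the energy fluctuate by $R^{d/2}$. These two facts are incompatible when $d\le4$.

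### Related works

Three lines of work are relevant.

The first is the linear theory. After [23], the scaling limits of the corrector and of the solution were obtained in [22, 18, 2], and their pathwise structure in [12]. Central limit theorems for the effective conductance, which is the quadratic case of $\mathcal E_\varepsilon$, are proved in [5, 27, 29, 17].

The second concerns nonlinear problems. Rates of convergence and bounds on fluctuations are known for convex energies and monotone operators [3, 14, 10]. For non-convex energies, Neukamm and Schäffner [25] obtained error estimates for periodic media under small loads. The closest result that we know is due to Neukamm, Schäffner and Varga [26], who bound the random error for laminates at strains close to a rotation. The obstacles in the general case are discussed in [10, Section 3.3.4]. We are not aware of an earlier limit law for the fluctuations of a non-convex integral functional of this type.

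The third is the theory of disordered systems. The comparison of $R^{d-2}$ with $R^{d/2}$ goes back to Larkin [20] and to Imry and Ma [19]. Aizenman and Wehr [1] made it rigorous for spin systems with a continuous symmetry, and Section 6 adapts their idea. Deforming in two opposite directions to cancel the first-order cost is a device used in [16]. Chatterjee [8] proved a central limit theorem for the random field Ising model by approximating derivatives of the free energy by local functions. We follow that general plan, with a weaker notion of approximation.

### Organization of the paper

Section 2 contains the assumptions and results. Section 3 reduces the central limit theorem to a statement on the derivative of the energy with respect to the noise. Section 4 recalls known estimates and expresses this derivative through almost minimizers. Its spatial averages are identified in Section 5, and its dependence on the distant noise is removed in Section 6. Sections 7 and 8 complete the proofs. The Appendix contains two elementary inequalities and a non-Gaussian example.

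## 2. Precise setting and results

Throughout, $2\le d\le4$. We write $Q_r(y)$ for the open cube of side $r$ centered at $y$, $Q_r=Q_r(0)$, and $|F|_*=1+|F|$.

**The medium.** Let $\zeta$ be a white noise on $\mathbb R^d$, realized on $\Omega=\mathcal D'(\mathbb R^d)$. The expectation is $\langle\cdot\rangle$, and $\mathcal F(B)$ is the $\sigma$-algebra generated by the noise in $B$. Translations act by $(\tau_x\zeta)(\varphi)=\zeta(\varphi(\cdot-x))$. A random variable $\psi$ is identified with the stationary field $\psi(x)=\psi\circ\tau_x$. We write $\partial_y$ for the Malliavin (vertical) derivative, $\partial^*$ for its adjoint, and $\mathscr L=\partial^*\partial$.

A *cylindrical* variable has the form $A(\zeta(\rho))$, with $\rho\in C_c^\infty(\mathbb R^d;\mathbb R^N)$ and $A\in C_b^2(\mathbb R^N;\mathbb R^n)$. Set $\operatorname{size}(\rho)=N+r+\|\rho\|_{C^{d+2}}$, where $r\ge1$ is minimal such that $\rho$ is supported in $\bar B_r$. The coefficient field is assumed to be of the form

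$$a=\sum_kA_k(\zeta(\rho_k)),\qquad \sum_k\|A_k\|_{C^2}\operatorname{size}(\rho_k)^j<\infty\quad\text{for every }j.\tag{2.1}$$

A single term gives a smooth function of a Gaussian field with finite range of dependence. By (2.1), there is a bounded, integrable, radially non-increasing $K$ with

$$|\partial_ya(x)|+|\nabla_y\partial_ya(x)|\le K(y-x).\tag{2.2}$$

We fix cylindrical variables $(\psi_k)_{k\ge1}$ whose span is dense in $L^2(\Omega;\mathbb R^n)$, scaled so that $\sum\psi_k$ satisfies (2.1). They can be taken as small as we wish. For $\theta\in[-1,1]^{\mathbb N}$, the field $a^\theta=a+\sum\theta_k\psi_k$ again satisfies (2.1).

**The energy.** Let $1<p<\infty$, and let $W:\mathbb R^n\times\mathbb R^{m\times d}\to\mathbb R$ be continuous. We assume that there are Borel functions $\sigma(a,F)$ and $S(a,F)$ such that

$$\Lambda^{-1}|F|^p-\Lambda\le W(a,F)\le\Lambda|F|_*^p,\qquad|\sigma|\le\Lambda|F|_*^q,\qquad|S|\le\Lambda|F|_*^{p-1},\tag{2.3}$$

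and, whenever $|H|\le|F|_*$,

$$W(a+b,F+H)\le W(a,F)+\sigma\cdot b+S\cdot H+\Lambda\big(|F|_*^q|b|^2+|F|_*^{p-2}|H|^2\big).\tag{2.4}$$

The constant $\Lambda$ need only be uniform for $a,b$ in bounded sets, and $q$ is specified below. Condition (2.4) bounds second derivatives from above only, so it is preserved under minima. Using it in both directions gives

$$|W(a+b,F+H)-W(a,F)|\le C\big(|F|_*^q|b|+|F|_*^{p-1}|H|\big)\qquad(|H|\le|F|_*/2).\tag{2.5}$$

Let $U$ be a bounded connected Lipschitz domain and $g\in W^{1,p}(U;\mathbb R^m)$. Let $V$ be a closed subspace of $W^{1,p}$ that contains $W_0^{1,p}$ and no non-zero constant. This covers Dirichlet, mixed and traction conditions. We work in either of two cases.

- **(A)** $q=p/2$.
- **(B)** $p=q=2$, and $|S(a,F)-\mathbf A(a)F|\le\Lambda$ for a $C^1$ map $\mathbf A$ into the symmetric positive definite operators on $\mathbb R^{m\times d}$. Moreover, $U$ is $C^1$, $V=H_0^1$, and $g$ is Lipschitz.

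Case (B) contains (1.1), for smooth $\mu>0$ and $T_i$, as well as the quadratic energies $\frac12F\cdot\mathbf A(a)F$ with smooth $\mathbf A$. Case (A) contains (1.1) with constant $\mu$. For $p\ge2$ and $\kappa>0$, it also contains $W_0(a,F)+\kappa|F|^p$, where $W_0$ is any polynomial in $F$ of degree at most $p/2$ with coefficients smooth in $a$.

Fix $\beta\in[p',\infty)$, with $\beta\ge5$ in case (B). Given $P\in L^\beta(U;\mathbb R^{m\times d})$ and a Lipschitz functional $J$ on $L^1(U;\mathbb R^m)$, we set

$$I_\varepsilon(v)=\int_U\big(W(a(x/\varepsilon),\nabla v)-P\cdot\nabla v\big)+J(v),\qquad\mathcal E_\varepsilon=\inf_{g+V}I_\varepsilon .$$

**The homogenized problem.** For $b\in L^\infty(\Omega;\mathbb R^n)$ and a cube $Q$, let

$$\mu^b(Q,F)=\inf_{\varphi\in W_0^{1,p}(Q)}\frac1{|Q|}\int_QW(b(x),F+\nabla\varphi),\qquad W^b_{\rm hom}(F)=\lim_{\ell\to\infty}\langle\mu^b(Q_\ell,F)\rangle .$$

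We write $W_{\rm hom}=W_{\rm hom}^a$, and $I_{\rm hom}$ for $I_\varepsilon$ with $W$ replaced by $W_{\rm hom}$. The homogenized problem is *well posed* if it has a minimizer $\bar u$ such that $\nabla v_j\to\nabla\bar u$ in measure for every minimizing sequence $(v_j)$ of $I_{\rm hom}$.

A matrix $F$ is *regular* if $t\mapsto W_{\rm hom}^{a+t\psi_k}(F)$ is differentiable at $0$ for every $k$. In physical terms, the medium is not at a first-order transition at strain $F$. A map $\bar u$ is regular if $\nabla\bar u(x)$ is regular for almost every $x$. For regular $F$, there is at most one $s_F\in L^2(\Omega;\mathbb R^n)$ such that

$$\langle s_F\cdot\psi_k\rangle=\frac d{dt}\Big|_{t=0}W_{\rm hom}^{a+t\psi_k}(F)\qquad(k\ge1).$$

When $s_F$ and $s_{F'}$ exist, we define

$$\Gamma_F=\int_{\mathbb R^d}s_F(x)\cdot\partial_0a(x)\,dx,\qquad\mathsf Q(F,F')=\big\langle\Gamma_F\,(\mathscr L+1)^{-1}\Gamma_{F'}\big\rangle.\tag{2.6}$$

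**Theorem 2.1 (Gaussian fluctuations).** *Assume that the homogenized problem is well posed and that its minimizer $\bar u$ is regular. Then $s_{\nabla\bar u(x)}$ exists for almost every $x$ and defines an element of $L^2(U\times\Omega)$. With $M_\varepsilon(y)=\mathbf 1_U(\varepsilon y)\,\Gamma_{\nabla\bar u(\varepsilon y)}(y)$, we have*

$$\varepsilon^{-d/2}\big(\mathcal E_\varepsilon-\langle\mathcal E_\varepsilon\rangle\big)-\varepsilon^{d/2}\,\partial^*(\mathscr L+1)^{-1}M_\varepsilon\longrightarrow0\quad\text{in }L^2(\Omega).\tag{2.7}$$

*The variable $\varepsilon^{-d/2}(\mathcal E_\varepsilon-\langle\mathcal E_\varepsilon\rangle)$ converges in law, and in variance, to a centered Gaussian of variance $\int_U\mathsf Q(\nabla\bar u,\nabla\bar u)$. For finitely many such problems with the same $a,W,U$, the limit is jointly Gaussian, with covariances $\int_U\mathsf Q(\nabla\bar u_i,\nabla\bar u_j)$.*

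**Theorem 2.2 (The assumptions are generic).** *Fix $a,W,U,V,g,J$, and consider the problem with medium $a^\theta$ and load $P$.*

1. *For every $P$ and almost every $\theta$ (for the product of uniform measures), every minimizer of $I_{\rm hom}$ is regular.*
2. *The assumptions of Theorem 2.1 hold for all $(\theta,P)$ in a dense $G_\delta$ subset of $[-1,1]^{\mathbb N}\times L^\beta$.*
3. *For the traction problem in case (A), with $V=\{v:\int_{\partial U}v=0\}$, $J=0$ and constant $P$, they hold for almost every $(\theta,P)\in[-1,1]^{\mathbb N}\times\mathbb R^{m\times d}$.*

The next statement covers competing macroscopic states, such as two buckled shapes.

**Corollary 2.3 (Several minimizers).** *Assume that $I_{\rm hom}$ has finitely many minimizers $\bar u_1,\dots,\bar u_k$, all regular, and that every minimizing sequence has a subsequence whose gradients converge in measure. Then, almost surely for small $\varepsilon$, we have $\mathcal E_\varepsilon=\min_i\mathcal E_{\varepsilon,i}$, where the vector $\varepsilon^{-d/2}(\mathcal E_{\varepsilon,i}-\langle\mathcal E_{\varepsilon,i}\rangle)_i$ converges to a Gaussian vector with covariances $\int_U\mathsf Q(\nabla\bar u_i,\nabla\bar u_j)$.*

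We also obtain the fluctuations of the deformation, after averaging over the load. Let $P'\in L^\beta$, and let $\mathcal E_\varepsilon(t)$ be the energy under the load $P+tP'$. It is concave in $t$. At each point of differentiability, $\int_UP'\cdot\nabla v$ tends to $\mathcal U_\varepsilon(t):=-\mathcal E_\varepsilon'(t)$ along every minimizing sequence.

**Corollary 2.4 (Deformations).** *Let $\chi\in C_c^1(\mathbb R)$. Suppose that the assumptions of Theorem 2.1 hold, with minimizer $\bar u_t$, for almost every $t\in\operatorname{supp}\chi$. Then $\varepsilon^{-d/2}\int\chi\,(\mathcal U_\varepsilon-\langle\mathcal U_\varepsilon\rangle)\,dt$ converges in law to a centered Gaussian of variance*

$$\iint\chi'(t)\chi'(t')\int_U\mathsf Q(\nabla\bar u_t,\nabla\bar u_{t'})\,dx\,dt\,dt'.$$

**Remark 2.5.** For $W=\frac12F\cdot\mathbf A(a)F$, every $F$ is regular, and $s_F=\frac12(F+\nabla\phi_F)\cdot\mathbf A'(a)(F+\nabla\phi_F)$, where $\phi_F$ is the corrector. The mixed derivative $\partial_F\partial_{F'}\mathsf Q$ at $F=F'=\xi$ is then the continuum version of the matrix $\mathsf Q^{(\xi)}$ of [23]. Letting $\chi$ approach a Dirac mass in Corollary 2.4 gives the variance found in [18].

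**Remark 2.6.** The assumptions of Theorem 2.1 cannot simply be dropped. Proposition A.3 gives an example in case (A), in each dimension, with a non-Gaussian limit.

**Remark 2.7.** We have $\mathsf Q(F,F)\ge\langle\Gamma_F\rangle^2$, which gives a criterion for positive variance. Suppose that $n=1$, $\sigma\ge c>0$, and $a=A(\zeta(\rho))$ with $A'>0$ and $\int\rho>0$. Choose the $\psi_k$ with kernels of mean zero, which is possible since such kernels are dense in $L^2(\mathbb R^d)$. Section 5 obtains $s_{\nabla\bar u}$ as a weak limit of values of $\sigma$, so $s_{\nabla\bar u}\ge c$. Hence $\langle\Gamma_{\nabla\bar u}\rangle\ge c\langle A'(\zeta(\rho))\rangle\int\rho>0$ for each medium $a^\theta$ to which the theorem applies.

**Remark 2.8.** The method gives no rate of convergence. The restriction $d\le4$ is used only in (6.9), and we do not know whether it is necessary.

## 3. Helffer–Sjöstrand representation

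We set $L=1/\varepsilon$ and $U_L=LU$. For a random field $Y$ on $\mathbb R^d$, let

$$\|Y\|_{r,L}=\Big(L^{-d}\int_{\mathbb R^d}\langle|Y(y)|^r\rangle\,dy\Big)^{1/r}.$$

Let $\Pi_k$ be the projection on the $k$-th Wiener chaos, on which $\mathscr L$ acts as multiplication by $k$. We refer to [28] for Gaussian calculus.

**Proposition 3.1 (Representation of fluctuations).** *For $X,X'$ in the domain of $\partial$,*

$$X-\langle X\rangle=\partial^*(\mathscr L+1)^{-1}\partial X,\qquad\operatorname{Cov}(X,X')=\int\langle\partial_yX\,(\mathscr L+1)^{-1}\partial_yX'\rangle\,dy .$$

*For every square-integrable field $Y$, $\|\partial^*(\mathscr L+1)^{-1}Y\|_2^2\le\int\langle Y(y)(\mathscr L+1)^{-1}Y(y)\rangle\,dy$.*

*Proof.* The identities follow from $\partial\mathscr L=(\mathscr L+1)\partial$, as in [23, Proposition 3.1]. If $Y$ takes values in the $k$-th chaos, then $\partial^*Y$ lies in the $(k+1)$-th chaos and $\|\partial^*Y\|_2^2\le(k+1)\int\langle Y^2\rangle$. Summing over $k$ gives the inequality. ∎

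As in stochastic two-scale convergence [7], we associate with $Y$ its *unfolding* $\hat Y(x)=Y(Lx)\circ\tau_{-Lx}$. This is an isometry from the norm $\|\cdot\|_{2,L}$ onto $\mathcal H=L^2(\mathbb R^d\times\Omega)$, and it commutes with $\mathscr L$. Define $T_L\hat Y=L^{-d/2}\partial^*(\mathscr L+1)^{-1}Y$. By Proposition 3.1,

$$\|T_LD\|_2\le\|(\mathscr L+1)^{-1/2}D\|_{\mathcal H}\le\|D\|_{\mathcal H}.\tag{3.1}$$

**Proposition 3.2 (Normal approximation).** *For fixed $D\in\mathcal H$, the bounded-Lipschitz distance between the law of $T_LD$ and the centered Gaussian law of the same variance tends to $0$ as $L\to\infty$.*

*Proof.* By (3.1), it suffices to consider a dense set of $D$. Take finite sums $\sum_i\varphi_i(x)Z_i$, where $\varphi_i\in C_c(\mathbb R^d)$ and each $Z_i$ is a polynomial in variables $\zeta(\rho)$ with $\rho\in C_c^\infty$. Decompose the corresponding field $Y$ along unit cubes. This writes $L^{d/2}T_LD$ as a sum of $O(L^d)$ centered variables with a fixed finite range of dependence. Their fourth moments are bounded, by hypercontractivity. The central limit theorem for finitely dependent variables applies. ∎

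Let $E_L=L^d\mathcal E_{1/L}$, and let $D_L$ be the unfolding of $y\mapsto\partial_yE_L$. Our goal is to prove that

$$\Pi_kD_L\to\Pi_kD\ \text{ in }\mathcal H\text{ for every }k,\qquad\text{where }D(x)=\mathbf 1_U(x)\,\Gamma_{\nabla\bar u(x)}.\tag{3.2}$$

It suffices to prove this along a subsequence of an arbitrary sequence $L\to\infty$. We fix such a sequence, and we allow countably many extractions.

## 4. Estimates on almost minimizers

We first recall three known results. Adding a constant, we assume from now on that $W\ge0$ on the relevant bounded set of values of $a$.

**Theorem 4.1 (Qualitative homogenization [11, 21]).** *For bounded $b$, $\mu^b(Q_\ell,F)\to W^b_{\rm hom}(F)$ almost surely and in $L^1(\Omega)$. The limit is continuous and has $p$-growth from above and below. Almost surely, $\int_UW(b(x/\varepsilon),\nabla v)$ $\Gamma$-converges in $L^p(U)$ to $\int_UW^b_{\rm hom}(\nabla v)$, and recovery sequences for $v$ can be taken in $v+W_0^{1,p}$.*

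The terms involving $P$ and $J$ are sequentially weakly continuous in $W^{1,p}$, and the Poincaré inequality holds on $V$. Hence $\mathcal E_\varepsilon\to\min I_{\rm hom}$ almost surely. By (2.5), the functions $\mu^b(Q,\cdot)$ are locally equi-Lipschitz, so that

$$\Big\langle\sup_{|F|\le M}|\mu^b(Q_\ell,F)-W^b_{\rm hom}(F)|\Big\rangle\to0\qquad\text{for every }M.\tag{4.1}$$

**Theorem 4.2 (Decomposition lemma [15, Lemma 1.2]).** *A bounded sequence in $W^{1,p}(U)$ has a subsequence $v_j\rightharpoonup v$ for which there are $w_j\in v+W_0^{1,p}$ such that $w_j\rightharpoonup v$, the family $|\nabla w_j|^p$ is equi-integrable, and $|\{\nabla w_j\ne\nabla v_j\}|\to0$.*

The boundary values are obtained from the statement in [15] by replacing $w_j$ with $v+\chi_j(w_j-v)$, for cut-off functions $\chi_j$ that tend to $1$ slowly enough.

**Theorem 4.3 (Annealed Calderón–Zygmund estimate [31, Theorem 1.1]).** *Let $U$ be $C^1$. Let $\mathbf A$ be a stationary, uniformly elliptic coefficient field (systems are allowed) whose Hölder norm on $B_1$ has all moments. Assume the spectral gap inequality $\operatorname{Var}X\le C\langle\int(\int_{B_1(x)}|\partial X/\partial\mathbf A|)^2dx\rangle$. If $f$ is a random field and $w\in H^1_0(U_L)$ solves $\nabla\cdot(\mathbf A\nabla w+f)=0$, then*

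$$\int_{U_L}\langle|\nabla w|^5\rangle\le C\int_{U_L}\langle|f|^6\rangle^{5/6},$$

*with $C$ independent of $L\ge1$.*

This is needed only in case (B). The field $\mathbf A(a(x))$ satisfies its assumptions, by (2.1), (2.2) and the Gaussian Poincaré inequality.

For $v\in g+V$ and $u=Lv(\cdot/L)$, write $H_L(u)=L^dI_{1/L}(v)$, so that $E_L=\inf H_L$. We call a family of fields $Y_L$ *equi-integrable* if it is bounded in $\|\cdot\|_{1,L}$ and $\lim_{M\to\infty}\limsup_L\|Y_L\mathbf 1_{|Y_L|>M}\|_{1,L}=0$.

**Proposition 4.4 (Derivative of the energy).** *The variable $E_L$ is in the domain of $\partial$, and*

$$\|\partial E_L\|_{2,L}+\|\nabla_y\partial_yE_L\|_{2,L}\le C.\tag{4.2}$$

*There are measurable competitors $u_L$ with $H_L(u_L)\le E_L+1$ such that $\mathbf 1_{U_L}|\nabla u_L|_*^{2q}$ is equi-integrable and, with $\sigma_L=\mathbf 1_{U_L}\sigma(a,\nabla u_L)$,*

$$\Big\|\partial_yE_L-\int\sigma_L(x)\cdot\partial_ya(x)\,dx\Big\|_{2,L}\to0.\tag{4.3}$$

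*Proof.* *Step 1.* Let $0<\eta\le1$. Comparison with $g$ shows that every $u$ with $H_L(u)<E_L+\eta$ satisfies

$$\int_{U_L}|\nabla u|^p\le CL^d.\tag{4.4}$$

In case (A), let $u^\eta$ be the first such element of a fixed countable dense family.

In case (B), we claim that $u^\eta$ can be chosen with $\|\mathbf 1_{U_L}\nabla u^\eta\|_{5,L}\le C$. We use linearization at infinity, in the spirit of [9]. Let $g_L=Lg(\cdot/L)$. By Fatou's lemma, $H_L$ is lower semicontinuous on $g_L+W^{1,1}_0$. Ekeland's principle [13] gives $u$ with $H_L(u)<E_L+\eta$ and $H_L(u+\varphi)\ge H_L(u)-\|\nabla\varphi\|_{L^1}$ for all $\varphi$.

Under $u\mapsto u+\varphi$, the term involving $J$ changes by at most $CL^{-1}\|\varphi\|_{L^1}\le C\|\nabla\varphi\|_{L^1}$. Hence (2.4) yields

$$\Big|\int\big(S(a,\nabla u)-P(\cdot/L)\big)\cdot\nabla\varphi\Big|\le C\|\nabla\varphi\|_{L^1}\qquad(\varphi\in C_c^\infty(U_L)).$$

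By the Hahn–Banach theorem, $w=u-g_L$ solves $\nabla\cdot(\mathbf A(a)\nabla w+f)=0$ for some $f$ with $|f|\le C+|P(\cdot/L)|$.

Let $\mathcal N$ be the supremum of $\int|\nabla w|^5$ over all $f$ obeying this bound. By Fatou's lemma, it suffices to take the supremum over a countable $L^2$-dense set. Apply Theorem 4.3 to the maximizer among the first $j$ elements of this set, and let $j\to\infty$. This gives $\langle\mathcal N\rangle\le CL^d$.

Now fix a countable dense subset of $g_L+W_0^{1,5}$. Let $u^\eta$ be its first element with $H_L<E_L+\eta$ and $\int|\nabla(u^\eta-g_L)|^5<\mathcal N+1$. This proves the claim.

In both cases, $\sigma^\eta=\mathbf 1_{U_L}\sigma(a,\nabla u^\eta)$ satisfies $\|\sigma^\eta\|_{2,L}\le C$.

*Step 2.* Fix $L$. By (2.2), (2.5) and (4.4), $E_L$ is Lipschitz under the shifts $\zeta\mapsto\zeta+h$, $h\in L^2(\mathbb R^d)$. It therefore belongs to the domain of $\partial$, and its difference quotients in a direction $h$ converge almost surely to $\int h\,\partial E_L$ [6, Section 5.11].

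Let $Z^\eta(y)=\int\sigma^\eta(x)\cdot\partial_ya(x)\,dx$. By (2.4),

$$E_L(\zeta+th)-E_L(\zeta)\le\eta+t\int hZ^\eta+C_{L,h}\,t^2 .$$

Taking $t=\pm\sqrt\eta$, we get $\int hZ^\eta\to\int h\,\partial E_L$ almost surely along a sequence $\eta\to0$. By (2.2) and (4.4), the $Z^\eta$ lie in a deterministic compact subset of $L^2(\mathbb R^d)$. Hence $Z^\eta\to\partial E_L$ in $L^2(\mathbb R^d\times\Omega)$.

Young's inequality bounds $\|Z^\eta\|_{2,L}+\|\nabla Z^\eta\|_{2,L}$ uniformly, which gives (4.2). Taking $u_L=u^\eta$ with $\eta$ small enough in terms of $L$ gives (4.3).

*Step 3.* Equi-integrability is clear in case (B). In case (A), fix $\zeta$ and let $v_L=L^{-1}u_L(L\,\cdot)$. Suppose that, along a subsequence, $\int_{B_L}|\nabla v_L|^p\ge c>0$ for sets $B_L\subset U$ of vanishing measure. Theorem 4.2 then gives competitors $w_L$ with

$$I_{1/L}(v_L)-I_{1/L}(w_L)\ge c/\Lambda-o(1).$$

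This contradicts $I_{1/L}(v_L)\le\mathcal E_{1/L}+L^{-d}$. So $|\nabla v_L|^p$ is equi-integrable on $U$ for every $\zeta$. We conclude by (4.4) and dominated convergence. ∎

Truncating $\sigma_L$ in (4.3) shows that

$$(\partial E_L)^2\text{ is equi-integrable},\qquad\|\mathbf 1_{U_L^c}\,\partial E_L\|_{2,L}\to0.\tag{4.5}$$

## 5. Spatial averages of the vertical derivative

In Sections 5–7, the assumptions of Theorem 2.1 are in force. Let $\mathrm{Av}_\ell Y(y)$ be the average of $Y$ over $Q_\ell(y)$. We say that a family $Y_L$ has the (deterministic) *profile* $\bar Y\in L^1(U)$ if

$$\lim_{\ell\to\infty}\limsup_{L\to\infty}\big\|\mathbf 1_{U_L}\big(\mathrm{Av}_\ell Y_L-\bar Y(\cdot/L)\big)\big\|_{1,L}=0 .$$

**Proposition 5.1 (Law of large numbers).** *The variable $s_{\nabla\bar u(x)}$ exists for almost every $x$, and $s_{\nabla\bar u}\in L^2(U\times\Omega)$. Along a subsequence, $\sigma_L\cdot\psi$ has profile $\langle s_{\nabla\bar u}\cdot\psi\rangle$ for every $\psi\in L^2(\Omega;\mathbb R^n)$.*

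*Proof.* For dyadic $\ell$, let $[Y]_\ell$ be the function obtained by averaging $Y$ on each cube of the grid $\ell\mathbb Z^d$. Let $f_L=\mathbf 1_{U_L}\nabla u_L$.

*Step 1.* We show that $u_L$ is almost affine on most large cubes. Along a subsequence, $\|[f_L]_\ell\|_{p,L}$ converges for every $\ell$, and the limit is non-increasing in $\ell$. For $\ell'\le\ell$, the norm of $\frac12([f_L]_{\ell'}+[f_L]_\ell)$ is at least that of $[f_L]_\ell$. The uniform convexity of $L^p$ therefore gives, for each dyadic $N$,

$$\lim_{\ell\to\infty}\limsup_L\big\|[f_L]_{\ell/N}-[f_L]_\ell\big\|_{p,L}=0 .$$

On each grid cube contained in $U_L$, let $r_{L,\ell}$ be $u_L$ minus the affine map with the same mean and the same mean gradient. Set $r_{L,\ell}=0$ elsewhere. Lemma A.1 and (4.4) give

$$\lim_{\ell\to\infty}\limsup_L\|\ell^{-1}r_{L,\ell}\|_{p,L}=0.\tag{5.1}$$

Let $\kappa_k(x)=\mathbf 1_U(x)\frac d{dt}\big|_{t=0}W^{a+t\psi_k}_{\rm hom}(\nabla\bar u(x))$. We will prove that

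$$\lim_{\ell\to\infty}\limsup_L\big\|[\sigma_L\cdot\psi_k]_\ell-\kappa_k(\cdot/L)\big\|_{1,L}=0.\tag{5.2}$$

By (5.1), it suffices to prove convergence along any sequence $(\ell_j,L_j)$ with

$$\ell_j\to\infty,\qquad L_j/\ell_j\to\infty,\qquad\delta_j:=\|\ell_j^{-1}r_{L_j,\ell_j}\|_{p,L_j}\to0 .$$

For $x\in U$, write

$$v_j(x)=L_j^{-1}u_{L_j}(L_jx),\qquad F_j(x)=[f_{L_j}]_{\ell_j}(L_jx),\qquad e_j^b(x)=[\mathbf 1_{U_{L_j}}W(b,\nabla u_{L_j})]_{\ell_j}(L_jx).$$

*Step 2.* For each bounded $b$, we have

$$\big(W^b_{\rm hom}(F_j)-e^b_j\big)_+\to0\quad\text{in measure on }U\times\Omega.\tag{5.3}$$

Indeed, apply Lemma A.2 in each grid cube $Q\subset U_{L_j}$. It bounds $\mu^b(Q,F_j)-e_j^b$ by a quantity of $L^1(U\times\Omega)$ norm at most $C/N+CN^{2p}\delta_j^p$, where $N$ is arbitrary. The other cubes have vanishing total measure after rescaling. The set $\{|F_j|>M\}$ has measure at most $CM^{-p}$. On its complement, (4.1) and stationarity allow us to replace $\mu^b$ by $W^b_{\rm hom}$.

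*Step 3.* We show that

$$F_j\to\nabla\bar u\quad\text{and}\quad e^a_j\to W_{\rm hom}(\nabla\bar u)\quad\text{in measure on }U\times\Omega.\tag{5.4}$$

Choose $\gamma_j\to0$ with $\delta_j/\gamma_j\to0$. Extend $v_j$ boundedly to $W^{1,p}(\mathbb R^d)$, and mollify it on the scale $\gamma_j\ell_j/L_j$. The result $\tilde v_j$ is bounded in $W^{1,p}(U)$, and $\tilde v_j-v_j\to0$ in $L^p$. Outside layers of relative width $\gamma_j$ around the faces of the cubes, the $L^p$ norm of $\nabla\tilde v_j-F_j$ over the interior cubes and $\Omega$ is at most $C\delta_j/\gamma_j$. Thus $\nabla\tilde v_j-F_j\to0$ in measure.

Along a subsequence of any given subsequence, this convergence and (5.3) with $b=a$ hold in measure on $U$, for almost every $\zeta$. Fix such a $\zeta$ for which also $\mathcal E_\varepsilon\to\min I_{\rm hom}$. Apply Theorem 4.2 to any subsequence of $\tilde v_j$, obtaining $v$ and $w_j$. Since $v_j\rightharpoonup v$, we have $v\in g+V$, and so $w_j\in g+V$.

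The functions $(W_{\rm hom}(\nabla w_j)-e^a_j)_+$ are equi-integrable and tend to $0$ in measure, hence in $L^1(U)$. Moreover $\int_Ue_j^a\le\int_UW(a(L_jx),\nabla v_j)$. Since the lower-order terms are weakly continuous,

$$I_{\rm hom}(w_j)\le I_{1/L_j}(v_j)+o(1)=\min I_{\rm hom}+o(1).$$

Well-posedness gives $\nabla w_j\to\nabla\bar u$ in measure. Hence $v=\bar u$ and $F_j\to\nabla\bar u$ in measure. It follows that $\limsup\int_Ue_j^a\le\int_UW_{\rm hom}(\nabla\bar u)$, while $(W_{\rm hom}(\nabla\bar u)-e_j^a)_+\to0$ in $L^1(U)$. So $e_j^a\to W_{\rm hom}(\nabla\bar u)$ in $L^1(U)$. The limits do not depend on the subsequences, and (5.4) follows.

*Step 4.* Since $q\le p$, (2.4) gives, for $|t|\le1$,

$$e_j^{a+t\psi_k}\le e^a_j+t\,[\sigma_{L_j}\cdot\psi_k]_{\ell_j}(L_j\,\cdot)+Ct^2(1+e_j^a).$$

By (5.3) and (5.4), up to an error that tends to $0$ in measure,

$$W_{\rm hom}^{a+t\psi_k}(\nabla\bar u)-W_{\rm hom}(\nabla\bar u)\le t\,[\sigma_{L_j}\cdot\psi_k]_{\ell_j}(L_j\,\cdot)+Ct^2|\nabla\bar u|_*^p .$$

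Divide by small $t$ of either sign. Since $\bar u$ is regular, the averages converge to $\kappa_k$ in measure. They are bounded in $L^2$ and supported in shrinking neighborhoods of $U$, so they converge in $L^1$. This proves (5.2).

*Step 5.* We have $\|\mathrm{Av}_{\ell'}(Y-[Y]_\ell)\|_{1,L}\le C(\ell/\ell')\|Y\|_{1,L}$. Hence (5.2) shows that $\sigma_L\cdot\psi_k$ has profile $\kappa_k$.

The unfoldings $\hat\sigma_L$ are bounded in $L^2(U\times\Omega)$. Let $s$ be a weak limit point. The functions $\langle\hat\sigma_L(x)\cdot\psi_k\rangle=\langle(\sigma_L\cdot\psi_k)(Lx)\rangle$ converge to $\kappa_k$ in the sense of distributions. So, for almost every $x$, we have $\langle s(x)\cdot\psi_k\rangle=\kappa_k(x)$ for all $k$. That is, $s(x)=s_{\nabla\bar u(x)}$. The result extends to all $\psi$ by linearity and the bound $\|\sigma_L\cdot\psi\|_{1,L}\le C\|\psi\|_2$. ∎

**Corollary 5.2 (Averages of the derivative).** *For $\psi\in L^\infty(\Omega)$ and $h\in C_c^\infty(\mathbb R^d)$, the field*

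$$X(y)=\psi(y)\int h(x')\,\partial_{y+x'}E_L\,dx'\tag{5.5}$$

*has profile $\bar X=\big\langle\psi\int h(x')\,\Gamma_{\nabla\bar u}(x')\,dx'\big\rangle$.*

*Proof.* By (4.3), up to a negligible error,

$$X(y)=\int(\sigma_L\cdot b_x)(y+x)\,dx,\qquad b_x=\Big(\psi\int h(x')\,\partial_{x'}a(x)\,dx'\Big)\circ\tau_{-x}.$$

By (2.2), $\int\|b_x\|_\infty dx<\infty$. A fixed translation does not change a profile. So $X$ has profile $\int\langle s_{\nabla\bar u}\cdot b_x\rangle\,dx$, which equals $\bar X$ by stationarity. ∎

## 6. Insensitivity to the distant noise

The aim of this section is to replace the spatial average in Corollary 5.2 by an average over the nearby noise, with the distant noise frozen.

**Proposition 6.1 (Insensitivity).** *Along a subsequence, for every $r$ and every $\mathcal F(Q_r)$-measurable $\psi\in L^2(\Omega)$,*

$$\lim_{R\to\infty}\limsup_{L\to\infty}\big\|\big\langle\psi\,(D_L-D)\,\big|\,\mathcal F(Q_R^c)\big\rangle\big\|_{\mathcal H}=0 .$$

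We begin with the cost of translating the noise in a cube. Fix $e\in\mathbb R^d$, and fix $\chi\in C_c^\infty(Q_2)$ equal to $1$ on $Q_1$. For $|t|\le1$, let

$$\Phi_t(x)=x+t\,\chi\Big(\frac{x-z}R\Big)e,\qquad j_t=\det\nabla\Phi_t=1+\frac tR\,e\cdot\nabla\chi\Big(\frac{\cdot-z}R\Big).$$

We take $R$ so large that $|\nabla\Phi_t-\mathrm{Id}|\le1/4$. Define $\zeta_t(\varphi)=\zeta(j_t^{1/2}\,\varphi\circ\Phi_t)$. This is again a white noise. It agrees with $\zeta$ outside $Q_{2R}(z)$, and on $Q_R(z)+te$ it is the translate by $te$ of the noise in $Q_R(z)$. Set

$$\Delta=E_L(\zeta_1)+E_L(\zeta_{-1})-2E_L(\zeta),\qquad w_R(x)=(1+|x|/R)^{-d-1}.$$

**Lemma 6.2 (Cost of a translation).** *There is an equi-integrable family $Y_L\ge0$, supported in $U_L$ and independent of $e,R,z$, such that whenever $Q_{2R}(z)\subset U_L$,*

$$\Delta\le2+o_L(z)+CR^{-2}\int w_R(x-z)\,Y_L(x)\,dx.\tag{6.1}$$

*Here $C$ does not depend on $L,R,z$, the field $o_L$ is non-negative, and $\|o_L\|_{1,L}\to0$ for fixed $R$.*

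*Proof.* Let $u=u_L(\zeta)$. We use $u\circ\Phi_t^{-1}$ as a competitor for $E_L(\zeta_t)$. After a change of variables, its elastic energy is

$$\int_{U_L}j_t\,W(a_t,F_t),\qquad a_t(x)=a(\Phi_t(x);\zeta_t),\qquad F_t=\nabla u\,(\nabla\Phi_t)^{-1}.$$

We have $a_t(x)=\sum_kA_k(\zeta(\rho_{k,t,x}))$, where

$$\rho_{k,t,x}(y)=j_t(y)^{1/2}\rho_k\big(\Phi_t(y)-\Phi_t(x)\big).$$

If $r_k$ is the radius associated with $\rho_k$, this function is supported in $B_{2r_k}(x)$. On that ball, $|\chi(\frac{y-z}R)-\chi(\frac{x-z}R)|\le Cr_k/R$. Therefore

$$\|\partial_t^i\rho_{k,t,x}\|_{C^d}\le C\operatorname{size}(\rho_k)^CR^{-i}\qquad(i=1,2).$$

These derivatives vanish unless $B_{2r_k}(x)$ meets $Q_{2R}(z)$, and in that case $1\le Cr_k^{d+1}w_R(x-z)$.

Let $\|\zeta\|_r=\sup\{|\zeta(\varphi)|:\varphi\in C_c^\infty(B_r),\ \|\varphi\|_{C^d}\le1\}$. For each $j$, its $L^j(\Omega)$ norm is at most $C_jr^d$. By (2.1), the variable

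$$G=1+\sum_k\|A_k\|_{C^2}\operatorname{size}(\rho_k)^{C}\,(1+\|\zeta\|_{2r_k})^2$$

has all moments, where the exponent $C$ depends only on $d$. For $i=1,2$, we obtain

$$|\partial_t^ia_t(x)|\le CR^{-i}w_R(x-z)\,G(x),\qquad|\partial_t^iF_t(x)|\le CR^{-i}w_R(x-z)\,|\nabla u(x)|.$$

Write $W_t=W(a_t,F_t)$. Since $j_t$ is affine in $t$,

$$j_1W_1+j_{-1}W_{-1}-2W_0=(W_1+W_{-1}-2W_0)+(j_1-1)(W_1-W_{-1}).$$

Apply (2.4) at $(a_0,F_0)$ to the first bracket. The linear terms involve only $a_1+a_{-1}-2a_0$ and $F_1+F_{-1}-2F_0$, which are of order $R^{-2}$. Apply (2.5) to the second bracket. The sum is at most

$$CR^{-2}w_R(x-z)\big(|\nabla u|_*^p+|\nabla u|_*^qG^2\big).$$

Since $p\le2q$, we can take $Y_L=\mathbf 1_{U_L}(|\nabla u_L|_*^{2q}+G^4)$.

The gradient of $u\circ\Phi_t^{-1}-u$ has integral zero. So the lower-order terms change by at most

$$o_L(z)=C\|P(\cdot/L)-P(z/L)\|_{L^{p'}(Q_{2R}(z))}\|\nabla u\|_{L^p(Q_{2R}(z))}+CL^{-1}\|\nabla u\|_{L^1(Q_{2R}(z))}.$$

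We set $o_L(z)=0$ if $Q_{2R}(z)\not\subset U_L$. Then $\|o_L\|_{1,L}\to0$, by (4.4) and the continuity of translations in $L^{p'}$. The constant $2$ comes from $H_L(u)\le E_L+1$. ∎

We also need an $L^2$ bound. The conditional expectation of $E_L$ given $\mathcal F(Q_{2R}(z)^c)$ is unchanged when $\zeta$ is replaced by $\zeta_t$. The conditional Gaussian Poincaré inequality thus gives $\|\Delta\|_2^2\le16\int_{Q_{2R}(z)}\langle(\partial E_L)^2\rangle$. By (4.2),

$$L^{-d}\int_{U_L}\|\Delta\|_2\,dz\le CR^{d/2}.\tag{6.2}$$

*Proof of Proposition 6.1.*

*Step 1 (Test variables).* Fix $r\ge1$ and $h\in C_c^\infty(Q_r)$. Let $\psi=\gamma(\zeta(h),\zeta(h_1),\dots,\zeta(h_i))$, where $\gamma$ is smooth with compact support and $h_1,\dots,h_i\in C_c^\infty(Q_r)$. For fixed $h$, such $\psi$ are dense in $L^2(\mathcal F(Q_r))$. The variable

$$\Psi=\zeta(h)\psi-\int h\,\partial\psi$$

is bounded, centered and $\mathcal F(Q_r)$-measurable. With $X$ as in (5.5), Gaussian integration by parts gives

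$$\langle E_L\Psi(y)\Theta\rangle=\langle X(y)\Theta\rangle\qquad\text{for bounded }\mathcal F(Q_r(y)^c)\text{-measurable }\Theta.\tag{6.3}$$

*Step 2 (Choice of scales).* For a field $Z$, write $Z^R(y)=\langle Z(y)\,|\,\mathcal F(Q_R(y)^c)\rangle$. For $r'\le R$,

$$\|Z^{r'}-Z^R\|^2_{2,L}=\|Z^{r'}\|_{2,L}^2-\|Z^R\|_{2,L}^2 .$$

Suppose that $Z$ is bounded in $\|\cdot\|_{2,L}$. Along a subsequence, $\|Z^R\|_{2,L}$ converges for each integer $R$, and the limit is non-increasing in $R$. Hence, over integers,

$$\lim_{r'\to\infty}\ \sup_{R\ge r'}\ \limsup_L\|Z^{r'}-Z^R\|_{2,L}=0.\tag{6.4}$$

We arrange this for $Z=X$ and for $Z=Y_L\wedge M$, $M\in\mathbb N$.

*Step 3 (Changes of measure).* Fix $e\in\mathbb R^d$ and $\lambda\ge1$. Take $R$ large and $z$ with $Q_{2R}(z)\subset U_L$. Constants $C$ may depend on $r,h,\psi,e$, and any dependence on $\lambda$ or $r'$ is displayed.

Let $y_1,\dots,y_N$ be the points of $z+(r\mathbb Z^d\cap Q_{R/2})$, so that $N\asymp R^d$. Let $\mathcal G=\mathcal F(Q_{2R^2}(z)^c)$, and write

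$$\delta_eX(y)=X(y+e)+X(y-e)-2X(y).$$

Let $\epsilon_j\in\{\pm1\}$ be the sign of $\langle\delta_eX(y_j)\,|\,\mathcal G\rangle$. For $t\in\{0,\pm1\}$ and $0\le\nu\le\lambda$, define

$$\Theta^t_\nu=\prod_{j=1}^N\big(1+\nu N^{-1/2}\epsilon_j\Psi(y_j+te)\big).$$

The factors are positive for large $R$. Given $\mathcal G$, they are independent with mean $1$. So any sub-product $\Theta$ satisfies $\langle\Theta\,|\,\mathcal G\rangle=1$ and $\langle\Theta^4\rangle\le C_\lambda$.

These densities hardly affect local expectations. Precisely, for $y\in Q_{R^2}(z)$, $r'\le R$, and a $\mathcal G$-measurable sign $\epsilon$,

$$|\langle\epsilon Z(y)(\Theta-1)\rangle|\le\operatorname{err}_Z(y):=C_\lambda\|Z^{r'}(y)-Z^{3R^2}(y)\|_2+C_{\lambda,r'}R^{-d/2}\|Z(y)\|_2.\tag{6.5}$$

To see this, remove from $\Theta$ the boundedly many factors whose cubes $Q_r(y_j+te)$ meet $Q_{r'}(y)$. The remaining product $\Theta'$ satisfies $\|\Theta-\Theta'\|_2\le C_{\lambda,r'}N^{-1/2}$. We have $Q_{r'}(y)\subset Q_{2R^2}(z)\subset Q_{3R^2}(y)$. Hence $\epsilon(\Theta'-1)$ is $\mathcal F(Q_{r'}(y)^c)$-measurable, and it is orthogonal to the $\mathcal G$-measurable variable $Z^{3R^2}(y)$. Thus

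$$\langle\epsilon Z(y)(\Theta'-1)\rangle=\big\langle\epsilon\,(Z^{r'}(y)-Z^{3R^2}(y))(\Theta'-1)\big\rangle,$$

and (6.5) follows.

Set $\mathrm{Err}_Z=L^{-d}\int_{U_L}\operatorname{err}_Z$. For the fields of Step 2, (6.4) shows that $\mathrm{Err}_Z\to0$ when $L$, $R$ and $r'$ tend to infinity in this order.

*Step 4 (Second differences).* We estimate $\langle\Delta\Theta_\lambda^0\rangle$ from both sides. By construction, $\Theta_\lambda^0(\zeta)=\Theta_\lambda^t(\zeta_t)$. Since $\zeta_t$ has the law of $\zeta$,

$$\langle\Delta\Theta^0_\lambda\rangle=\langle E_L\Theta_\lambda^1\rangle+\langle E_L\Theta_\lambda^{-1}\rangle-2\langle E_L\Theta_\lambda^0\rangle .$$

Differentiate the product in $\nu$. Then apply (6.3) and (6.5), with $\Theta$ the product without its $j$-th factor. This gives

$$\Big|\frac d{d\nu}\langle E_L\Theta^t_\nu\rangle-N^{-1/2}\sum_j\langle\epsilon_jX(y_j+te)\rangle\Big|\le N^{-1/2}\sum_j\operatorname{err}_X(y_j+te).$$

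By the choice of signs, $\langle\epsilon_j\delta_eX(y_j)\rangle=\|\langle\delta_eX(y_j)\,|\,\mathcal G\rangle\|_1$. For $y\in Q_R(z)$, the inclusions of Step 3 also give

$$\|\langle X(y)\,|\,\mathcal G\rangle-X^{3R^2}(y)\|_2\le\|X^{r'}(y)-X^{3R^2}(y)\|_2 .$$

Integrating over $\nu\in[0,\lambda]$, we obtain the lower bound

$$N^{-1/2}\langle\Delta\Theta_\lambda^0\rangle\ge\frac\lambda N\sum_j\big\langle|\delta_eX^{3R^2}(y_j)|\big\rangle-\frac{C\lambda}N\sum_{j,t}\operatorname{err}_X(y_j+te).\tag{6.6}$$

For the upper bound, write $\Theta=\Theta_\lambda^0$ and let $T\ge1$. We have $\|\Theta\mathbf 1_{\Theta>T}\|_2\le C_\lambda/T$. By (6.1),

$$\langle\Delta\Theta\rangle\le\frac{C_\lambda}T\|\Delta\|_2+2+T\langle o_L(z)\rangle+CR^{-2}\int w_R(x-z)\,\langle Y_L(x)\Theta\mathbf 1_{\Theta\le T}\rangle\,dx.\tag{6.7}$$

For $x\in Q_{R^2}(z)$, (6.5) gives

$$\langle Y_L(x)\Theta\mathbf 1_{\Theta\le T}\rangle\le\langle Y_L(x)\rangle+\operatorname{err}_{Y_L\wedge M}(x)+T\langle(Y_L(x)-M)_+\rangle.\tag{6.8}$$

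For the other $x$, we use the bound $T\langle Y_L(x)\rangle$. The integral of $w_R$ is $O(R^d)$, and its integral outside $Q_{R^2}$ is $O(R^{d-1})$.

We now integrate (6.6) and (6.7) over $z$, divide by $L^d$, and use (6.2). A layer of width $CR$ along $\partial U_L$ is negligible, because $X$ is bounded in $\|\cdot\|_{2,L}$. Up to terms that vanish as $L\to\infty$, the result is

$$\begin{aligned}\lambda\big\|\mathbf 1_{U_L}\delta_eX^{3R^2}\big\|_{1,L}\le{}&CR^{d/2-2}\Big(1+\frac TR+T\|(Y_L-M)_+\|_{1,L}+\mathrm{Err}_{Y_L\wedge M}\Big)\\&+\frac{C_\lambda}T+C\lambda\,\mathrm{Err}_X.\end{aligned}\tag{6.9}$$

Since $d\le4$, we have $R^{d/2-2}\le1$. Let $L,R,r',M,T$ tend to infinity in this order. The upper limit of the right-hand side is at most a constant independent of $\lambda$. As $\lambda$ is arbitrary,

$$\lim_{R\to\infty}\limsup_L\big\|\mathbf 1_{U_L}\delta_eX^{3R^2}\big\|_{1,L}=0\qquad\text{for every }e.\tag{6.10}$$

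*Step 5 (Conclusion).* Average (6.10) over $e\in Q_\ell$, using the reverse Fatou lemma. This shows that $X^{3R^2}-\mathrm{Av}_\ell(X^{3R^2})$ tends to $0$ in the same sense.

For $x\in Q_\ell(y)$ and $R\ge\ell$, we have $Q_{3R^2}(x)\subset Q_{4R^2}(y)\subset Q_{5R^2}(x)$. Therefore

$$\big\|\mathrm{Av}_\ell(X^{3R^2})-(\mathrm{Av}_\ell X)^{4R^2}\big\|_{2,L}\le\|X^{3R^2}-X^{5R^2}\|_{2,L},$$

which tends to $0$ by (6.4). Conditional expectation is a contraction in $L^1$, and the profile $\bar X$ is deterministic. Letting $\ell\to\infty$ and using Corollary 5.2, we get

$$\lim_{R\to\infty}\limsup_L\big\|\mathbf 1_{U_L}(X^{3R^2}-\bar X(\cdot/L))\big\|_{1,L}=0 .$$

Extend $\bar X$ by zero. By (4.5), we can replace this norm by $\|\cdot\|_{2,L}$ and drop the indicator. The resulting norm is monotone in the size of the cube. After unfolding, the statement reads

$$\lim_{R\to\infty}\limsup_L\big\|\langle\psi D_L^h\,|\,\mathcal F(Q_R^c)\rangle-\langle\psi D^h\rangle\big\|_{\mathcal H}=0.\tag{6.11}$$

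Here $D_L^h$ is the unfolding of $\int h(x')\partial_{\cdot+x'}E_L\,dx'$, and $D^h=\int h(x')\,D\circ\tau_{x'}\,dx'$.

For $R\ge r$, independence and the conditional Cauchy–Schwarz inequality give

$$\|\langle\psi Z\,|\,\mathcal F(Q_R^c)\rangle\|_{\mathcal H}\le\|\psi\|_2\|Z\|_{\mathcal H}.$$

So (6.11) extends from a countable dense set to all $\psi\in L^2(\mathcal F(Q_r))$. If $h$ is a probability density supported in $Q_\delta$, then $\|D_L^h-D_L\|_{\mathcal H}\le C\delta$ by (4.2), and $D^h\to D$ as $\delta\to0$. We can thus remove $h$, using only countably many choices of $r$ and $h$. Finally, $\langle\psi D\,|\,\mathcal F(Q_R^c)\rangle\to\langle\psi D\rangle$ in $\mathcal H$, because white noise has a trivial tail. ∎

## 7. Proof of Theorem 2.1

The assertion on $s_{\nabla\bar u}$ is part of Proposition 5.1. By (2.2), it implies that $D\in\mathcal H$. Fix $k\ge0$, and let $Z_L=D_L-D$. Let $\mathsf P_{r,R}$ be the conditional expectation given $\mathcal F(Q_r\cup Q_R^c)$.

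*Step 1.* We show that, for every $r$,

$$\lim_{R\to\infty}\limsup_L\|\mathsf P_{r,R}\Pi_kZ_L\|_{\mathcal H}=0.\tag{7.1}$$

Let $f$ be the symmetric kernel of $\Pi_{k+1}E_L$. The kernel of $\Pi_kD_L(x)$ is

$$(y_1,\dots,y_k)\mapsto(k+1)\,f(Lx,Lx+y_1,\dots,Lx+y_k).$$

The bound (4.2) controls the gradient of $f$ in its first variable, and hence, by symmetry, in every variable. So the gradients of this kernel in $y_1,\dots,y_k$ are bounded in $L^2(dx\,dy)$, uniformly in $L$.

Partition $Q_r$ into cubes $Q'$ of side $\delta$. Let $\mathsf P^\delta$ be the conditional expectation given $\mathcal F(Q_r^c)$ and the variables $\zeta(\mathbf 1_{Q'})$. It acts on kernels by averaging each variable over the cubes $Q'$. The Poincaré inequality gives $\|(1-\mathsf P^\delta)\Pi_kD_L\|_{\mathcal H}\le C_k\delta$, and $(1-\mathsf P^\delta)D\to0$ as $\delta\to0$. It is therefore enough to prove (7.1) with $\mathsf P^\delta$ inserted, for fixed $\delta$.

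The projections $\mathsf P^\delta$, $\mathsf P_{r,R}$ and $\Pi_k$ commute. The range of their product is contained in $\mathcal V\otimes L^2(\mathcal F(Q_R^c))$, where $\mathcal V$ is the finite-dimensional space of polynomials of degree at most $k$ in the $\zeta(\mathbf 1_{Q'})$. If $(\varphi_i)$ is an orthonormal basis of $\mathcal V$, then

$$\|\mathsf P^\delta\mathsf P_{r,R}\Pi_kZ_L\|_{\mathcal H}^2\le\sum_i\big\|\langle\varphi_iZ_L\,|\,\mathcal F(Q_R^c)\rangle\big\|_{\mathcal H}^2 .$$

Proposition 6.1 now gives (7.1).

*Step 2.* Given $\eta>0$, use (7.1) to choose successively $r_0<r_1<\dots<r_{k+1}$ with

$$\limsup_L\|\mathsf P_{r_i,r_{i+1}}\Pi_kZ_L\|_{\mathcal H}\le\eta\qquad(0\le i\le k).$$

On kernels, $\mathsf P_{r_i,r_{i+1}}$ is multiplication by the indicator that none of $y_1,\dots,y_k$ lies in $Q_{r_{i+1}}\setminus Q_{r_i}$. Any $k$ points miss at least one of these $k+1$ disjoint annuli. Hence

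$$\limsup_L\|\Pi_kZ_L\|_{\mathcal H}^2\le(k+1)\eta^2 .$$

This proves (3.2).

*Step 3.* Since $Z_L$ is bounded in $\mathcal H$, (3.2) implies

$$\|(\mathscr L+1)^{-1/2}(D_L-D)\|_{\mathcal H}\to0.\tag{7.2}$$

By Proposition 3.1, $\varepsilon^{-d/2}(\mathcal E_\varepsilon-\langle\mathcal E_\varepsilon\rangle)=T_LD_L$, and $D$ is the unfolding of $M_\varepsilon$. So (3.1) and (7.2) give (2.7). For two problems, the covariance formula and (7.2) give

$$\varepsilon^{-d}\operatorname{Cov}(\mathcal E_\varepsilon,\mathcal E'_\varepsilon)=\big(D_L,(\mathscr L+1)^{-1}D_L'\big)_{\mathcal H}\longrightarrow\int_U\mathsf Q(\nabla\bar u,\nabla\bar u').$$

Proposition 3.2, applied to linear combinations, gives joint convergence in law. ∎

## 8. Proof of Theorem 2.2 and of the corollaries

**Lemma 8.1 (Dependence on the medium).** *For $b,\psi$ in a bounded subset of $L^\infty(\Omega;\mathbb R^n)$,*

$$|W_{\rm hom}^{b+\psi}-W_{\rm hom}^b|(F)\le C\|\psi\|_\infty|F|_*^p,\qquad\big(W_{\rm hom}^{b+\psi}+W_{\rm hom}^{b-\psi}-2W_{\rm hom}^b\big)(F)\le C\|\psi\|_\infty^2|F|_*^p .$$

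*Proof.* An almost optimal $\varphi$ for $\mu^b(Q,F)$ satisfies $\int_Q|F+\nabla\varphi|_*^p\le C|Q||F|_*^p$. Use it as a competitor for $b\pm\psi$, apply (2.4), and let the cube grow. For the first bound, also exchange the roles of $b$ and $b+\psi$. ∎

*Proof of Theorem 2.2.* Let $\mathcal E(\theta,P)=\min I_{\rm hom}$. Minimizers are bounded in $W^{1,p}$, locally uniformly in $P$. By Lemma 8.1, $\mathcal E$ is Lipschitz on bounded sets as a function of $(a^\theta,P)\in L^\infty\times L^\beta$. It is also concave in $P$.

*Step 1.* Let $\mathbf e_k$ be the $k$-th coordinate vector, and set

$$\omega_k(t)=t^{-1}\big(2\mathcal E(\theta,P)-\mathcal E(\theta+t\mathbf e_k,P)-\mathcal E(\theta-t\mathbf e_k,P)\big).$$

By Lemma 8.1, $\theta_k\mapsto W_{\rm hom}(F)$ is semiconcave. So it has one-sided derivatives $\partial_k^+\le\partial_k^-$, and for $0<t\le1$,

$$(\partial_k^--\partial_k^+)W_{\rm hom}(F)\le t^{-1}\big(2W_{\rm hom}^{a^\theta}-W_{\rm hom}^{a^\theta+t\psi_k}-W_{\rm hom}^{a^\theta-t\psi_k}\big)(F)+Ct|F|_*^p .$$

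Any minimizer $\bar u$ for $\theta$ is a competitor for $\theta\pm t\mathbf e_k$. Hence

$$0\le\int_U(\partial_k^--\partial_k^+)W_{\rm hom}(\nabla\bar u)\le\omega_k(t)+Ct.\tag{8.1}$$

A Lipschitz function of one variable is differentiable almost everywhere. By Fubini's theorem, for almost every $\theta$ we have $\omega_k(t)\to0$ for all $k$. By (8.1), this proves part 1.

For part 2, note that the set of $(\theta,P)$ such that $\omega_k(t)<1/j$ for some $t\in(0,1/j)$ is open. It is dense by the preceding argument. On the intersection of these sets over $j$ and $k$, all minimizers are regular.

*Step 2.* For well-posedness we use the classical argument behind Stegall's variational principle [30]. Let $\mathcal O_j$ be the set of $(\theta,P)$ such that, for some $\delta>0$,

$$\sup_{\|P'\|_{L^\beta}\le\delta}\big(2\mathcal E(\theta,P)-\mathcal E(\theta,P+P')-\mathcal E(\theta,P-P')\big)<\delta/j .$$

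This set is open. It is dense, because a continuous convex function on the separable reflexive space $L^\beta$ is Fréchet differentiable on a dense set [4].

Let $(\theta,P)\in\mathcal O_j$, and let $v,v'$ minimize $I_{\rm hom}$ up to an error $\eta$. Use them as competitors for the loads $P+P'$ and $P-P'$. This gives

$$\int_UP'\cdot(\nabla v-\nabla v')\le2\eta+\delta/j,\qquad\text{hence}\qquad\|\nabla v-\nabla v'\|_{L^{\beta'}}\le2\eta/\delta+1/j .$$

So the problem is well posed on $\bigcap_j\mathcal O_j$. Baire's theorem gives part 2.

*Step 3.* For the traction problem, $\mathcal E(\theta,P)=|U|\min_F(W_{\rm hom}(F)-P\cdot F)$. This concave function of $P$ is differentiable almost everywhere. At such a point, the minimizing $F$ is unique. By continuity and coercivity of $W_{\rm hom}$, the gradients of any minimizing sequence converge to it in measure. Part 3 now follows from Step 1 and Fubini's theorem. ∎

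*Proof of Corollary 2.3.* Choose $\delta>0$ smaller than half the mutual $L^1$ distances of the $\bar u_i$. Define $\mathcal E_{\varepsilon,i}$ by adding $(\|v-\bar u_i\|_{L^1}-\delta)_+$ to $J$. The corresponding homogenized problem is well posed, with minimizer $\bar u_i$, so Theorem 2.1 applies jointly to these energies.

Clearly $\mathcal E_\varepsilon\le\min_i\mathcal E_{\varepsilon,i}$. By $\Gamma$-convergence, almost surely for small $\varepsilon$, every $v$ with $I_\varepsilon(v)\le\mathcal E_\varepsilon+\varepsilon$ lies within $L^1$ distance $\delta$ of some $\bar u_i$. This gives equality. ∎

*Proof of Corollary 2.4.* Let $D_{L,t}$ and $D_t$ be the fields $D_L$ and $D$ for the load $P+tP'$. After an integration by parts, the variable of interest is $\int\chi'(t)\,T_LD_{L,t}\,dt$. The constant in (4.2) is locally uniform in $t$. Thus $t\mapsto D_{L,t}$ is bounded and weakly continuous, and its weak limit $t\mapsto D_t$ is bounded and measurable. By (7.2) and dominated convergence, the variable differs from $T_L\big(\int\chi'(t)D_t\,dt\big)$ by $o(1)$ in $L^2(\Omega)$, and its variance has the stated limit. Proposition 3.2 concludes the proof. ∎

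## Appendix: Two inequalities on cubes and a non-Gaussian example

**Lemma A.1.** *For every $\delta>0$ there is a dyadic $N$ such that, for every $v\in W^{1,p}((0,1)^d)$ of mean zero,*

$$\|v\|_{L^p}\le\delta\|\nabla v\|_{L^p}+N\|[\nabla v]_{1/N}\|_{L^p}.$$

*Proof.* Otherwise there are $v_N$ of mean zero and norm $1$, with $\|\nabla v_N\|_{L^p}\le1/\delta$ and $[\nabla v_N]_{1/N}\to0$. Then $\nabla v_N\rightharpoonup0$. By Rellich's theorem, $v_N\to0$ in $L^p$, which is a contradiction. ∎

**Lemma A.2 (De Giorgi's slicing).** *Let $Q$ be a cube of side $\ell$. Let $u=Fx+c+r$ on $Q$, where $F$ is the mean of $\nabla u$. For every integer $N\ge2$,*

$$|Q|\,\mu^b(Q,F)\le\int_QW(b,\nabla u)+\frac CN\int_Q|\nabla u|_*^p+CN^{2p}\int_Q|r/\ell|^p .$$

*Proof.* For $0\le i\le N$, let $Q^i$ be the concentric cube of side $(1-i/N^2)\ell$. Choose $i\ge1$ such that $Q^{i-1}\setminus Q^i$ carries at most a fraction $1/N$ of $\int_Q|\nabla u|^p$. Let $\chi$ be a cut-off function equal to $1$ on $Q^i$ and to $0$ outside $Q^{i-1}$, with $|\nabla\chi|\le CN^2/\ell$. Test with $\varphi=\chi r$. The claim follows from (2.3), $|Q\setminus Q^N|\le C|Q|/N$, and $|Q||F|^p\le\int_Q|\nabla u|^p$. ∎

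**Proposition A.3 (A non-Gaussian limit).** *Let $m=d$, $n=1$, and*

$$W(a,F)=\min_{\chi=\pm1}\big(|F-\chi\,\mathrm{Id}|^2+\chi a\big).$$

*Consider the traction problem with $P=0$ and $J=0$. If $\|a\|_\infty$ is small enough, depending only on $U$, then*

$$\mathcal E_\varepsilon=-\Big|\int_Ua(x/\varepsilon)\,dx\Big| .$$

*In particular, if also $a=A(\zeta(\rho))$ with $A$ odd, $A'>0$ and $\int\rho\ne0$, then $\varepsilon^{-d/2}\mathcal E_\varepsilon$ converges in law to minus the absolute value of a non-degenerate Gaussian.*

*Proof.* The maps with gradient $\pm\mathrm{Id}$ give the upper bound. Given $u$, let $\chi(x)$ be an optimal sign, and write $\nabla u=\chi\,\mathrm{Id}+f$. For $i\ne j$, we have $\nabla_j\chi=\nabla_if_{ij}-\nabla_jf_{ii}$. Let $\bar\chi$ be the mean of $\chi$. Nečas' inequality gives

$$\|\chi-\bar\chi\|_{L^2}\le C\|\nabla\chi\|_{H^{-1}}\le C\|f\|_{L^2}.$$

Let $\chi_0$ be the majority sign, and let $v=|\{\chi\ne\chi_0\}|$. Then $\|\chi-\bar\chi\|_{L^2}^2\ge2v$. So, for some $c=c(U)>0$,

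$$I_\varepsilon(u)\ge2cv-2\|a\|_\infty v+\chi_0\int_Ua(x/\varepsilon)\,dx .$$

This gives the lower bound when $\|a\|_\infty\le c$. The last assertion is the central limit theorem for the centered, finitely dependent field $a$. Its limiting variance is at least $|U|\big(\langle A'(\zeta(\rho))\rangle\int\rho\big)^2>0$. ∎
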